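\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\WF}{\operatorname{WF}_h}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Stability on non-trapping manifolds]{H\"older stability of an inverse spectral problem for the magnetic Schr\"odinger operator on a non-trapping manifold}
\author{Claude}
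\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every compact non-trapping Riemannian manifold the boundary spectral data determine the electric potential and the gauge class of the magnetic potential with H\"older stability. Every exponent below one is attained under an a priori Sobolev bound of sufficiently high order. Conjugate points, non-convex boundaries and non-trivial topology are allowed, and nothing is assumed about the geodesic ray transform or about the boundary values of the potentials. We also give two counterexamples. (1) The exponent one fails on the Euclidean disk. (2) On a certain trapping manifold every H\"older exponent fails, whatever the a priori Sobolev bound.
\end{abstract}
\maketitle

\section{Introduction and Statement of Results}

This paper concerns the stable recovery of the lower order terms of a magnetic Schr\"odinger operator from its Dirichlet eigenvalues and the Neumann traces of its eigenfunctions. The metric is known. Liu, Quan, Saksala and Yan \cite{LQSY} proved a H\"older estimate, with a small exponent, on simple manifolds and for potentials that agree on the boundary. They expected it to extend to geometries with a stably invertible geodesic ray transform.

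We show that the ray transform can be dispensed with: it is enough that no geodesic is trapped. It is then natural to ask whether H\"older stability holds on every compact manifold. We prove that it does not.

\subsection{Problem setting and main results}
Let $(M,g)$ be a smooth compact connected Riemannian manifold of dimension $n\ge2$ with non-empty boundary and outer unit normal $\nu$. We call it \emph{non-trapping} if there is no unit speed geodesic $[0,\infty)\to M$. Here geodesics solve the geodesic equation, and they may touch $\p M$. Simple manifolds are non-trapping, and so are all smooth bounded Euclidean domains.

For a real one-form $A$ and a real function $q$, let
\[
d_Au=du+iAu,\qquad P_{A,q}=d_A^*d_A+q .
\]
We write $\mathcal A(k,N)$ for the set of smooth real pairs $(A,q)$ with $\|A\|_{H^k}+\|q\|_{H^k}\le N$. The gauge group $\mathcal G$ consists of the $C^1$ maps $\kappa\colon M\to S^1$ with $\kappa|_{\p M}=1$. Replacing $A$ by $A+i\kappa^{-1}d\kappa$ conjugates $P_{A,q}$ by $\kappa$ and preserves the data. We therefore compare two pairs by
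\[
\mathbf d=\inf_{\kappa\in\mathcal G}\|A_1-A_2+i\kappa^{-1}d\kappa\|_{L^2(M)}+\|q_1-q_2\|_{L^2(M)}.
\]
If $H^1(M,\p M;\R)=0$, as on a simple manifold, the first term is $\|A_1^s-A_2^s\|_{L^2(M)}$. Here $A=A^s+d\phi$, $d^*A^s=0$, $\phi|_{\p M}=0$, is the Helmholtz decomposition.

\subsection{Inverse spectral problem}
For $\ell=1,2$, let $\lambda_{\ell,1}\le\lambda_{\ell,2}\le\cdots$ be the Dirichlet eigenvalues of $P_\ell=P_{A_\ell,q_\ell}$. Let $(\varphi_{\ell,j})_j$ be any corresponding orthonormal basis, and put $\psi_{\ell,j}=d_{A_\ell}\varphi_{\ell,j}(\nu)|_{\p M}$. The distance between the data used in \cite{LQSY} is
\[
\delta=\sum_{j\ge1}j^{-2m/n}\big(|\lambda_{1,j}-\lambda_{2,j}|+\|\psi_{1,j}-\psi_{2,j}\|_{H^{1/2}(\p M)}\big),\qquad m>\tfrac n2+1 .
\]
Our estimate holds with an arbitrary polynomial weight. For $p\ge0$ set
\[
\delta_p=\sup_{j\ge1}\,j^{-p}\big(|\lambda_{1,j}-\lambda_{2,j}|+\|\psi_{1,j}-\psi_{2,j}\|_{H^{-1/2}(\p M)}\big),
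\]
so that $\delta_{2m/n}\le C\delta$.

\begin{thm}\label{thm:main}
Let $(M,g)$ be non-trapping, $\theta\in(0,1)$ and $p\ge0$. There is $k=k(M,g,\theta,p)$ with the following property. For each $N>0$ there is $C>0$ such that
\[
\mathbf d\le C\delta_p^{\,\theta}\qquad\text{for all }(A_1,q_1),(A_2,q_2)\in\mathcal A(k,N).
\]
In particular, $\mathbf d\le C\delta^\theta$ if $p=2m/n$.
\end{thm}

Since $p$ is arbitrary, the theorem also covers finite data. Indeed, by Weyl's law the $j$th difference is $O(j^{2/n})$. So if the first $K$ differences are at most $\eps$, then $\mathbf d\le C(\eps^\theta+K^{-p'})$ for any prescribed $p'$, provided that $k$ is large.

The next result shows that the range of $\theta$ is optimal and that the geometric hypothesis cannot be removed.

\begin{thm}\label{thm:counter}
\begin{itemize}
\item[(a)] On the Euclidean unit disk, for any $m>2$, $k$ and $N>0$, there is no $C$ such that $\mathbf d\le C\delta$ on $\mathcal A(k,N)$.
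\item[(b)] For each $n\ge2$ there is a compact manifold $(M,g)$ of dimension $n$ on which, for any $m>\frac n2+1$, $k$, $N>0$ and $\theta>0$, there is no $C$ such that $\mathbf d\le C\delta^\theta$ on $\mathcal A(k,N)$.
\end{itemize}
In both cases the estimate fails, for a suitable choice of eigenbases, along pairs with $A_1=A_2$ in $M$ and $q_1=q_2$ near $\p M$.
\end{thm}

Theorem~\ref{thm:main} has a cost. Its order $k$ depends on the geometry and is larger than the orders used in \cite{LQSY}. It therefore does not supersede that paper for potentials of low regularity on simple manifolds. Also, $C$ is obtained by compactness. We do not determine which trapping manifolds admit a H\"older estimate.

\subsection{Inverse problem for the linearized operator}\label{ssec:lin}
Suppose that $M$ is non-trapping. Extend $g$ smoothly to the double $X$ of $M$. Then $\cO=X\setminus M$ is open and connected, and every geodesic of $X$ meets it. By compactness of $S^*X$, some open set $\omega_0\Subset\cO$ meets every geodesic. Fix an open set $\omega$ with $\omega_0\Subset\omega\Subset\cO$, and $\chi\in C_0^\infty(\cO)$ with $\chi=1$ on $\omega$.

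Let $P=P_{A,q}$ be an operator on $X$, and put $R(z)=(P-z)^{-1}$ and $D_A=-id_A$. The derivative $V=V_v$ of $P$ in a real direction $v=(a,w)$ is the symmetric operator given by
\begin{equation}\label{eq:V}
(Vu,u')=\int\big\langle a,(D_Au)\overline{u'}+u\,\overline{D_Au'}\big\rangle_g+w\,u\overline{u'}\,dV_g .
\end{equation}
Note that $V_{(d\phi,0)}=i[P,\phi]$. For $\beta\in\N$ we measure the linearized data by
\[
\cD(v)=\sup\big\{|z|^{-\beta}\,|(VR(z)\chi f,R(\bar z)\chi f')|:\ \Im z=1,\ f,f'\in C^\infty(X),\ \|f\|_{L^2}=\|f'\|_{L^2}=1\big\}.
\]
We write $\|\cdot\|_r$ for the norm of $H^r(X)$, and $\|v\|_{(r)}=\|a\|_r+\|w\|_{r-1}$.

\begin{thm}\label{thm:lin}
For each $\beta$ there are $s,k\in\N$ with the following property. For each $N$ there is $C$ such that
\[
\|(b,w)\|_{(-s)}\le C\cD(v)
\]
for all $(A,q)\in\mathcal A(k,N)$ on $X$ and all real $v=(a,w)\in L^2(X)$ that vanish on $\cO$. Here $a=b+d\phi$, $d^*b=0$, is the Hodge decomposition on $X$.
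\end{thm}

\subsection{Previous literature}
Multidimensional uniqueness for a potential goes back to \cite{NSU}. On general manifolds it comes from the Boundary Control method \cite{Bel,BK,KKL} and Tataru's theorem \cite{Ta}; see \cite{KK} for magnetic potentials. The quantitative versions of this method give double logarithmic estimates \cite{BILL,FO,Lu}.

H\"older stability from spectral data was proved in Euclidean domains in \cite{AS} and on simple manifolds in \cite{BD}; see \cite{BCDKS} for asymptotic data. The magnetic potential was recovered stably in \cite{LQSY}, and Choulli and Takase \cite{CT} have since treated unbounded electric potentials. For the hyperbolic Dirichlet-to-Neumann map, we mention exponents close to one in the Euclidean case \cite{BY}, generic simple metrics \cite{Mo}, certain caustics \cite{BZ}, and hyperbolic trapped sets without conjugate points \cite{AG}. As far as we know, the H\"older estimates on manifolds all rest on the inversion of a ray transform. Such an inversion is not available on a general non-trapping manifold, and on surfaces conjugate points cause cancellation of singularities \cite{MSU}. Exact controllability was used in \cite{LO,OYY} to recover low frequencies stably, and \cite{OYY} linearizes the Boundary Control method.

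Arnaiz and Guillarmou \cite{AG} suggested that H\"older stability should fail in general. Exponential instability for the wave equation with measurements in a limited region is proved in \cite{BLOS}. Theorem~\ref{thm:counter}(b) concerns the whole boundary and the whole spectrum.

\subsection{Outline for the proof of the main results}
We use waves that are scattered backwards. That single scattering has a pseudodifferential normal operator, and that multipathing adds artifacts to it, is well known in seismic imaging \cite{Bey,Ra,St}. Our main observation is that in backscattering the artifacts come from \emph{strictly lower frequencies}. They can therefore be absorbed in a Sobolev norm of sufficiently negative order. The remaining compact error is removed by a Boundary Control argument. We pass to the nonlinear problem by interpolation, as in \cite{SU}, and we treat the spectral data by a variant of the method of \cite{AS,LQSY}.

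For Theorem~\ref{thm:counter}(b) we take two potentials on a cylinder that differ by a small rotation, so that the eigenvalues coincide. We arrange that each Neumann trace is almost a single Fourier mode, on which the rotation acts by a constant phase.

Section~\ref{sec:prelim} collects preliminaries, and Section~\ref{sec:back} contains the backscattering estimate. Theorems~\ref{thm:lin}, \ref{thm:main} and \ref{thm:counter} are proved in Sections~\ref{sec:lin}, \ref{sec:main} and \ref{sec:counter}, respectively.

\section{Geodesics and Unique Continuation}\label{sec:prelim}

\subsection{Geodesics}
Let $\Phi_t$ be the Hamiltonian flow of $|\xi|_g^2$ on $T^*X$, and let $\pi\colon T^*X\to X$ be the projection.

\begin{lem}\label{lem:geo}
For each $\rho\in S^*X$ there is $L\ne0$ such that $\pi\Phi_L\rho\in\omega$ and $\Phi_t\rho\ne\Phi_{-t}\rho$ for $0<t\le|L|$.
\end{lem}
\begin{proof}
The set of $L$ with $\pi\Phi_L\rho\in\omega$ is open and non-empty. If the orbit is not periodic, any non-zero element will do. If its least period is $T$, choose an element with $0<|L|<T/2$.
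\end{proof}

\subsection{Unique continuation}
In this subsection $P$ is the sum of $-\Delta_g$ and a first order operator with bounded coefficients, and it is self-adjoint on $H^2(X)$. We use three known facts. An eigenfunction that vanishes on an open set is zero. Waves propagate with speed at most one. Finally, if an $H^1$ solution of $(\p_t^2+P)u=0$ vanishes on $(-T,T)\times B$ with $B$ open, then it vanishes where $\dist(x,B)<T-|t|$; see \cite{Ta,LL}.

Let $r\ge0$ be such that $(P+C)^{r/2}$, for large $C$, has domain $H^r(X)$. For a ball $B\subset\omega$ and $f\in C_0^\infty((0,\infty)\times B)$, let $u^f$ solve $(\p_t^2+P)u^f=f$ with zero initial data. We call a bounded operator $K\colon H^r\to H^{-r}$ \emph{causal for $P$} if $Ku^f(t)$ is always supported in $\{\dist(\cdot,B)\le t\}$. The following lemma is a form of the Boundary Control method.

\begin{lem}\label{lem:local}
If $K$ is causal for $P$, and $K^*$ is causal for a second operator $P'$ of the same kind, then the Schwartz kernel of $K$ is supported on the diagonal.
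\end{lem}
\begin{proof}
Fix $B$ and $t$, and suppose that $\phi\in H^{-r}$ annihilates every $u^f(t)$. The odd function $\tau\mapsto P^{-1/2}\sin(\tau P^{1/2})\phi$ then vanishes on $(-t,t)\times B$. Its mollifications in $\tau$ take values in $H^2$, so unique continuation gives $\phi=0$ on $\{\dist(\cdot,B)<t\}$. By the Hahn--Banach theorem, every test function $\phi_1$ supported in this set is an $H^r$-limit of waves $u^f(t)$. Thus $K\phi_1$ is supported in $\{\dist(\cdot,B)\le t\}$. The same holds for $K^*$. It follows that the kernel vanishes near $(x,x')$ whenever $\dist(x,y)\ne\dist(x',y)$ for some $y\in\omega$.

If there is no such $y$, take $y\in\omega\setminus\{x,x'\}$ at which the common distance function is differentiable. The minimizing geodesics from $y$ to $x$ and to $x'$ have the same direction and the same length, so $x=x'$.
\end{proof}

\section{Backscattering Estimates}\label{sec:back}

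The aim of this section is the following estimate.

\begin{prop}\label{prop:high}
For each $\beta$ there are $s,k\in\N$ such that
\[
\|v\|_{(-s)}\le C\big(\cD(v)+\|d^*a\|_{-s-1}+\|v\|_{(-s-1/2)}\big)
\]
for all $(A,q)\in\mathcal A(k,N)$ on $X$ and all real $v=(a,w)\in L^2(X)$. The constant $C$ depends on $N$, but not otherwise on $(A,q)$.
\end{prop}

We use the semiclassical calculus of \cite{Zw}, with $0<h\le1$ and $U(t)=e^{-ithP}$. The letters $B,B_1,B_2$ denote compactly microlocalized pseudodifferential operators, with principal symbols $b,b_1,b_2$. By Egorov's theorem, $B(t)=U(t)BU(-t)$ is again such an operator. Its wave front set is $\Phi_t\WF(B)$, and its principal symbol $b^t=b\circ\Phi_{-t}$ does not depend on $(A,q)$. A remainder estimate of any given order involves finitely many derivatives of $(A,q)$. Once $s$ is fixed we need only finitely many such estimates, and this determines $k$.

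For real $\varrho\in C_0^\infty(\R)$ put
\[
G_\varrho=h\int\varrho(t)U(-t)VU(t)\,dt,\qquad v_h=(a,hw).
\]
We write $\mathcal E$ for any quantity that is $O(h^\infty)\|v\|_{(-s-1)}$, and $\|\cdot\|_\HS$ for the Hilbert--Schmidt norm. The first lemma describes a single scattering event.

\begin{lem}\label{lem:single}
Let $\xi_0\ne\eta_0$ be covectors at $x_0$, and let $\mathcal U$ be a neighborhood of $(x_0,\eta_0-\xi_0)$. Suppose that $\supp\varrho$, $\WF(B_1)$ and $\WF(B_2)$ lie in sufficiently small neighborhoods of $0$, $(x_0,\xi_0)$ and $(x_0,\eta_0)$. Then
\[
\|B_2G_\varrho B_1\|_\HS^2=h^{1-n}(\cN v_h,v_h)+O(\mathcal E^2),
\]
where $\cN$ is a matrix pseudodifferential operator whose full symbol is compactly supported in $\mathcal U$. Its principal symbol at $(x,\zeta)$ is the Hermitian form
\begin{equation}\label{eq:symbol}
(a,w)\mapsto\frac{c_n}{|\zeta|}\int_\R\int_{\zeta^\perp}\varrho(t)^2\,\big|b_1^t(x,\vartheta-\tfrac\zeta2)\,b_2^t(x,\vartheta+\tfrac\zeta2)\big|^2\,\big|2\langle a,\vartheta\rangle_g+w\big|^2\,d\vartheta\,dt,\qquad c_n>0.
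\end{equation}
\end{lem}
\begin{proof}
Put $C_1=B_1B_1^*$, $C_2=B_2^*B_2$ and $E_i=U(t'-t)C_i(t)$. By cyclicity of the trace,
\[
\|B_2G_\varrho B_1\|_\HS^2=\iint\varrho(t)\varrho(t')\operatorname{tr}\big(hV^*E_2\,hVE_1^*\big)\,dt\,dt'.
\]
Suppose first that $a=0$. Then the right-hand side is the quadratic form, evaluated at $hw$, of the kernel
\begin{equation}\label{eq:kernel}
\iint\varrho(t)\varrho(t')E_2(x,x')\overline{E_1(x,x')}\,dt\,dt'.
\end{equation}
Use coordinates near $x_0$ in which $\det g=1$. By the short time parametrix \cite[Chapter 10]{Zw}, modulo $O(h^\infty)$ in $C^\infty$,
\[
E_i(x,x')=(2\pi h)^{-n}\int e^{\frac ih((x-x')\cdot\xi-\tau\Psi(\tau,x,\xi))}e_i(t,\tau,x,\xi;h)\,d\xi,\qquad\tau=t'-t.
\]
Here $\Psi(0,x,\xi)=|\xi|_g^2$, and $e_i=|b_i^t|^2$ at $\tau=h=0$. The amplitudes $e_1$ and $e_2$ are supported near $(x_0,\xi_0)$ and $(x_0,\eta_0)$. Substituting $\tau=h\sigma$ and $x-x'=hy$ gives $E_i=h^{-n}k_i$, where
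\[
k_i=(2\pi)^{-n}\int e^{i(y\cdot\xi-\sigma\Psi(h\sigma,x,\xi))}e_i(t,h\sigma,x,\xi;h)\,d\xi .
\]

Since $\xi_0\ne\eta_0$, there are disjoint closed balls $\Xi_1,\Xi_2$ such that $\p_\xi\Psi$ maps $\supp e_i$ into the interior of $\Xi_i$. Outside the cone $\{y\in\sigma\Xi_i\}$ we have $|y-\sigma\p_\xi\Psi|\ge c(|y|+|\sigma|)$. There $k_i$ and its derivatives in $(x,y,h)$ decay rapidly in $(\sigma,y)$, by integration by parts. Everywhere they grow at most polynomially. The two cones meet only at the origin, so $k_2\overline{k_1}$ and its derivatives decay rapidly, uniformly in $h$.

Hence \eqref{eq:kernel} is $h^{1-n}$ times the kernel of a pseudodifferential operator with full symbol
\[
\iiint e^{-iy\cdot\zeta}\varrho(t)\varrho(t+h\sigma)\,k_2\overline{k_1}\,dy\,d\sigma\,dt .
\]
This symbol vanishes unless $\zeta=\eta-\xi$ with $(x,\xi)\in\supp e_1$ and $(x,\eta)\in\supp e_2$. At $h=0$ the integral in $\sigma$ produces the Dirac measure of $|\xi+\zeta|_g^2-|\xi|_g^2$. Putting $\xi=\vartheta-\zeta/2$, we obtain \eqref{eq:symbol}.

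For general $a$, formula \eqref{eq:V} places a component of $hD_A$ on one side of each component of $a$. We absorb these operators into $E_1$ and $E_2$. To leading order they multiply the amplitudes by $\xi$ and by $\eta$, respectively. The same computation applies, with $hw$ replaced by $\langle a,\xi+\eta\rangle_g+hw$.
\end{proof}

The second lemma says that the data control the sum of all scattering events between an entrance and an exit.

\begin{lem}\label{lem:data}
Let $\varrho=\varrho_-\varrho_+$, where $\varrho_\pm$ are smooth and real, $\varrho_\pm'$ have compact support, and $\varrho_\pm(t)=0$ for large $\pm t$. Assume that $\pi\Phi_t\WF(B_1)\subset\omega$ for $t\in\supp\varrho_-'$, and that $\pi\Phi_t\WF(B_2)\subset\omega$ for $t\in\supp\varrho_+'$. Then
\[
\|B_2G_\varrho B_1\|_\HS\le Ch^{-2\beta-1-n/2}\cD(v)+\mathcal E .
\]
\end{lem}
\begin{proof}
Let $\|f\|_{L^2}=\|f'\|_{L^2}=1$, and put $F=i\varrho_-'U(t)B_1f$ and $F'=i\varrho_+'U(t)B_2^*f'$. Let $u$ be the forward solution of $(i\p_t-hP)u=\chi F$, and let $u'$ be the backward solution with source $\chi F'$. By assumption, $(1-\chi)F$ and $(1-\chi)F'$ are $O(h^\infty)$ in $C^\infty$. So $u$ and $u'$ agree with $\varrho_-U(t)B_1f$ and $\varrho_+U(t)B_2^*f'$ to the same accuracy on bounded time intervals.

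Write $\hat u(z)=\int e^{ihzt}u\,dt$. For $\Im z=1$ we have $\hat u(z)=-h^{-1}R(z)\chi\hat F(z)$, and similarly for $\hat u'(\bar z)$. Plancherel's formula gives
\[
(B_2G_\varrho B_1f,f')+\mathcal E=h\int(Vu,u')\,dt=\frac1{2\pi}\int_{\Im z=1}\big(VR(z)\chi\hat F(z),R(\bar z)\chi\hat F'(\bar z)\big)\,dz .
\]
We have $\p_t^jF=O(h^{-j})$ in $L^2$, and multiplication by $z$ corresponds to $ih^{-1}\p_t$. Thus the last integral is at most $Ch^{-2\beta-1}\cD(v)$. This bounds the operator norm. Finally, $B_1=B_1B+O(h^\infty)$ for a suitable $B$, and $\|B\|_\HS\le Ch^{-n/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:high}]
Fix $\rho=(x_0,\xi_0)\in S^*X$, let $\rho^-=(x_0,-\xi_0)$, and take $L$ from Lemma~\ref{lem:geo}. If $\Phi_t\rho=(x(t),\xi(t))$, then $\Phi_t\rho^-=(x(-t),-\xi(-t))$. In particular $\pi\Phi_L\rho=\pi\Phi_{-L}\rho^-\in\omega$.

Choose $\varrho=\varrho_-\varrho_+$ equal to one near $0$, with $\varrho_\pm'$ supported very close to $\pm|L|$. Let $B_1$ and $B_2$ be microlocalized near $\rho^-$ and $\rho$, and elliptic at these points. Lemma~\ref{lem:data} applies to $B_2G_\varrho B_1$ if $L>0$. If $L<0$ it applies to the adjoint $B_1^*G_\varrho B_2^*$, which has the same norm.

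The two trajectories are distinct. So when they lie over the same point their velocities differ, and this happens only at finitely many times $t_0=0,t_1,\dots,t_I$ in $\supp\varrho$. At time $t_i$ the difference of the two covectors is $\zeta_i=\xi(t_i)+\xi(-t_i)\ne0$. Lemma~\ref{lem:geo} gives $\xi(t_i)\ne\xi(-t_i)$ for $i\ge1$. Therefore
\begin{equation}\label{eq:lower}
|\zeta_0|=2,\qquad 0<|\zeta_i|<2\quad(i\ge1).
\end{equation}

Write $\varrho=\varrho_\infty+\sum_i\varrho_i(\cdot-t_i)$, where each $\varrho_i$ is supported close to $0$ and $\varrho_\infty$ vanishes near every $t_i$. Then shrink $\WF(B_1)$ and $\WF(B_2)$. For $t\in\supp\varrho_\infty$ the sets $\pi\Phi_t\WF(B_1)$ and $\pi\Phi_t\WF(B_2)$ are now disjoint. As $V$ is local, this part contributes only $\mathcal E$. The $i$th part is unitarily equivalent to $B_2(t_i)G_{\varrho_i}B_1(t_i)$, and Lemma~\ref{lem:single} attaches to it an operator $\cN_i$. The triangle inequality gives
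\begin{equation}\label{eq:onerho}
\operatorname{Re}(\cN_0v_h,v_h)\le(I+2)\sum_{i\ge1}\operatorname{Re}(\cN_iv_h,v_h)+Ch^{-4\beta-3}\cD(v)^2+\mathcal E^2 .
\end{equation}

At $(x_0,2\xi_0)$ the weight in the symbol \eqref{eq:symbol} of $\cN_0$ is positive for $(t,\vartheta)$ near $0$. The symbol is thus positive definite on $\{(a,w):a\perp\zeta\}$ at that point and at nearby points. We add \eqref{eq:onerho} over finitely many $\rho$, chosen so that these neighborhoods cover $\{|\zeta|=2\}$. Let $\sigma$ and $\sigma'$ be the principal symbols of the operators obtained on the left and on the right. They are independent of $(A,q)$ and $s$, non-negative, and compactly supported away from the zero section. For some $c>0$ and $r_0<2$ we have, using \eqref{eq:lower},
\[
\sigma[a,w]\ge c(|a|^2+|w|^2)\quad\text{if }a\perp\zeta,\ 2\le|\zeta|\le2+c,\qquad\quad\supp\sigma'\subset\{|\zeta|\le r_0\}.
\]

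Take $s\ge2\beta+2$ and integrate the summed inequality against $h^{2s}\,dh/h$ over $(0,1]$. If $n(x,\zeta;h)=n_0(x,\zeta)+O(h)$ is a symbol compactly supported away from $\zeta=0$, then
\[
\int_0^1h^{2s}n(x,h\zeta;h)\,\frac{dh}h=\int_0^\infty h^{2s}n_0(x,h\zeta)\,\frac{dh}h\mod S^{-2s-1}\qquad(|\zeta|\ge1).
\]
We obtain
\[
\operatorname{Re}(\mathsf Nv,v)\le C\cD(v)^2+C\|v\|_{(-s-1/2)}^2 .
\]
Here $\mathsf N$ is a fixed classical system whose $aa$, $aw$ and $ww$ entries have orders $-2s$, $-2s-1$ and $-2s-2$. For $|\zeta|=1$ and $a\perp\zeta$, its principal symbol is
\[
\int_0^\infty r^{2s}(\sigma-\sigma')(x,r\zeta)[a,rw]\,\frac{dr}r\ \ge\ \big(c'2^{2s}-C'r_0^{2s}\big)(|a|^2+|w|^2),
\]
with $c',C'>0$ independent of $s$. Fix $s$ so large that the coefficient is positive. Adding a large multiple of $|\langle a,\zeta\rangle_g|^2$ then makes the symbol positive definite. This amounts to adding $C\|d^*a\|_{-s-1}^2$ to the quadratic form, and G\aa rding's inequality completes the proof.
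\end{proof}

\section{Proof of Theorem \ref{thm:lin}}\label{sec:lin}

\subsection{Injectivity}
The compactness argument will produce a distribution $v$, so we prove injectivity in that generality.

\begin{prop}\label{prop:inj}
For each $s$ there is $k$ with the following property. Let $(A,q)\in H^k(X)$ and $v=(a,w)\in H^{-s-1}(X)$ be real. If $(VR(z)f,R(\bar z)f')=0$ for $\Im z=1$ and all $f,f'\in C_0^\infty(\omega)$, then $w=0$ and $a$ is exact.
\end{prop}
\begin{proof}
Put $\sigma=s+n+2$ and $r=2\sigma+n$. We take $k$ so large that $P$ defines the Sobolev scale up to order $r+4$ and that its coefficients multiply these spaces. Then $V\colon H^\sigma\to H^{-\sigma}$ is bounded.

\emph{Step 1: $V$ is a commutator.} By analytic continuation, the hypothesis holds on the whole resolvent set. Near an eigenvalue $\lambda$, write $R(z)=(\lambda-z)^{-1}E+S+O(\lambda-z)$, where $E$ is the eigenprojection. By unique continuation, $E$ maps $C_0^\infty(\omega)$ onto the eigenspace. The double pole therefore gives $EVE=0$. The simple pole shows that $Yf:=(SVE+EVS)f$ vanishes on $\omega$ for $f\in C_0^\infty(\omega)$. Moreover,
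\[
(P-\lambda)Yf=(1-E)VEf=VEf.
\]
If $Ef=0$, unique continuation gives $Yf=0$. So we may define $K(Ef)=Yf$. On finite sums of eigenfunctions we then have
\begin{equation}\label{eq:K}
[P,K]=V,\qquad Ku|_\omega=0,\qquad(Ku,u')=-(u,Ku').
\end{equation}
For different eigenvalues, the last identity follows from the first. For a single eigenvalue it reads $(Yf,f')=0$.

\emph{Step 2: $K$ has finite order.} Take $\chi_0\in C_0^\infty(\omega)$ equal to one on $\omega_0$. For large $\lambda$ we have
\begin{equation}\label{eq:obs}
\|u\|_0\le C\|\chi_0u\|_0\qquad\text{on the range of }1_{[\lambda-1,\lambda+1]}(P).
\end{equation}
This is the usual consequence of geometric control \cite{RT}. Otherwise we would find normalized $u$ with $(h^2P-1)u=O(h^2)$ and $\chi_0u\to0$. Their defect measure would be a flow-invariant probability measure on $S^*X$ that vanishes over $\omega_0$; see \cite[Chapter 5]{Zw}. This is impossible, since every geodesic meets $\omega_0$.

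Let $\varphi$ be a normalized eigenfunction with large eigenvalue $\lambda$. Write $K\varphi=u_1+u_2$, where $u_1=1_{[\lambda-1,\lambda+1]}(P)K\varphi$. Then $\|u_2\|_{-\sigma}\le C\|V\varphi\|_{-\sigma}\le C\lambda^{\sigma/2}$. Since $u_1=-u_2$ on $\omega$, estimate \eqref{eq:obs} gives
\[
\|u_1\|_0^2\le C|(u_2,\chi_0^2u_1)|\le C\lambda^\sigma\|u_1\|_0 .
\]
Thus $\|K\varphi\|_{-\sigma}\le C\lambda^\sigma$. By Weyl's law $K$ extends to a bounded map $H^r\to H^{-r}$, and \eqref{eq:K} holds on $H^{r+2}$. In particular $Kf=0$ for $f\in C_0^\infty(\omega)$.

\emph{Step 3: $K$ is a multiplication operator.} For the waves of Section~\ref{sec:prelim} we have $(\p_t^2+P)Ku^f=Vu^f$, with zero initial data. The right-hand side is supported in $\supp u^f$. Finite speed of propagation, extended to distributions by duality, shows that $K$ is causal. So is $K^*=-K$. By Lemma~\ref{lem:local}, $K$ is a differential operator. Applying it to local polynomials shows that its coefficients lie in $H^{-r}$.

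Suppose that its order is $j\ge1$, with principal symbol $K_j$. As $[P,K]=V$ has order at most one, the Poisson bracket $\{|\xi|_g^2,K_j\}$ vanishes. The distribution $K_j$ is thus invariant under $\Phi_t$, and it vanishes over $\omega$. Hence $K_j=0$, a contradiction. So $K=i\phi$ for a real distribution $\phi$. Then $V=V_{(d\phi,0)}$, which means that $a=d\phi$ and $w=0$.
\end{proof}

\subsection{Stability}
\begin{proof}[Proof of Theorem \ref{thm:lin}]
Take $\chi_1\in C_0^\infty(\cO)$ equal to one near $\supp\chi$. Take also a connected smooth domain $\cO'\Subset\cO$ that contains $\supp\chi_1$, and normalize $\int_{\cO'}\phi=0$. In $\cO$ the form $b=-d\phi$ is closed and coclosed. Interior regularity and the Poincar\'e inequality give
\begin{equation}\label{eq:phi}
\|\chi_1\phi\|_2\le C\|b\|_{-s-1}.
\end{equation}
Put $a'=b+d(\chi_1\phi)=a-d\phi'$, where $\phi'=(1-\chi_1)\phi$. Since $\chi\phi'=0$, we have
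\[
\chi R(z)[P,\phi']R(z)\chi=\chi\big(\phi'R(z)-R(z)\phi'\big)\chi=0.
\]
Thus $\cD(a',w)=\cD(v)$. Proposition~\ref{prop:high}, applied to $(a',w)$, and \eqref{eq:phi} now yield
\begin{equation}\label{eq:fred}
\|(b,w)\|_{(-s)}\le C\cD(v)+C\|(b,w)\|_{(-s-1/2)} .
\end{equation}

Suppose that the theorem fails. Then there are $(A_i,q_i)\in\mathcal A(k,N)$ and $v_i$ with $\|(b_i,w_i)\|_{(-s)}=1$ and $\cD(v_i)\to0$. Pass to a subsequence along which $(A_i,q_i)$, $(b_i,w_i)$ and $\chi_1\phi_i$ converge weakly in their respective spaces. Call the limits $(A,q)$, $(b,w)$ and $\phi_\infty$. By \eqref{eq:fred} and Rellich's theorem, $(b,w)\ne0$.

If $k$ is large, $R_i(z)f\to R(z)f$ in $H^{s+n+2}$ for smooth $f$. So $(b+d\phi_\infty,w)$ satisfies the hypothesis of Proposition~\ref{prop:inj}. Hence $w=0$ and $b$ is exact. As $b$ is also coclosed, it vanishes, which is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

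In this section the pairs $(A_\ell,q_\ell)$ are bounded in $H^k(M)$, with $k\ge n+3$. The second pair need not be smooth. After adding the same constant to $q_1$ and $q_2$, we may assume that the Dirichlet realizations satisfy $P_\ell\ge1$. The min-max principle and elliptic regularity give, uniformly,
\begin{equation}\label{eq:weyl}
C^{-1}j^{2/n}\le\lambda_{\ell,j}\le Cj^{2/n},\qquad\|\psi_{\ell,j}\|_{H^{1/2}(\p M)}\le C\lambda_{\ell,j}.
\end{equation}
Put $v=(a,w)=(A_2-A_1,q_2-q_1)$, and extend it to $X$ by zero. Extend $(A_1,q_1)$ to $X$ by a bounded extension operator that preserves smoothness. We define $V$ and $\cD$ with respect to this extension.

\subsection{Connection between boundary spectral data and the linearized data}
Let $\mathfrak p_\ell$ be the sesquilinear form of $P_\ell$ on $H^1(M)$. If $(P_\ell-z)u=0$ in $M$ and $u|_{\p M}=f$, put $\Pi_\ell(z)f=d_{A_\ell}u(\nu)$. Write $\Pi=\Pi_2-\Pi_1$. Suppose that $(P_2-z)u_2=0$ and $(P_1-\bar z)u_1=0$, with boundary values $f$ and $f'$. Green's formula gives
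\begin{equation}\label{eq:green}
(\Pi(z)f,f')=(\mathfrak p_2-\mathfrak p_1)(u_2,u_1)=(Vu_2,u_1)+(|a|^2u_2,u_1).
\end{equation}

\begin{lem}\label{lem:DN}
There is $J=J(n,p)$ such that, for $\Im z=1$ and every $R\ge1$,
\[
\|\Pi(z)\|_{H^2(\p M)\to H^{-2}(\p M)}\le C|z|^J\big(R^{-1/2}\|v\|_{L^\infty}+R^J\delta_p\big).
\]
\end{lem}
\begin{proof}
The solution $u$ of $(P_\ell-z)u=0$ with boundary value $f$ has Fourier coefficients $-(f,\psi_{\ell,j})/(\lambda_{\ell,j}-z)$. Therefore
\[
(\Pi_\ell'(z)f,f')=-\sum_j\frac{(f,\psi_{\ell,j})(\psi_{\ell,j},f')}{(\lambda_{\ell,j}-z)^2}.
\]
Choose $J$ with $2(J-2)/n>p+1$. Comparing $J$th derivatives, we see that $\Pi_\ell(z)$ differs by a polynomial of degree less than $J$ from
\[
-z^J\sum_j\frac{(\,\cdot\,,\psi_{\ell,j})\psi_{\ell,j}}{\lambda_{\ell,j}^J(\lambda_{\ell,j}-z)}.
\]
Subtract the two series term by term and use \eqref{eq:weyl}. This gives a polynomial $T$ of degree less than $J$ such that
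\begin{equation}\label{eq:poly}
\|\Pi(z)-T(z)\|\le C|z|^J\delta_p\qquad\text{if }\dist(z,[1,\infty))\ge1 .
\end{equation}

Next let $z=-R$ and $\|f\|_{H^2}=\|f'\|_{H^2}=1$. In boundary normal coordinates $(r,y)$, put $u^0=\eta(r)e^{-\sqrt Rr}f(y)$, where $\eta$ is a real cutoff equal to one near $0$. Then $\|u^0\|_{L^2}\le CR^{-1/4}$, while $\|u^0\|_{H^1}$ and $\|(P_\ell+R)u^0\|_{L^2}$ are at most $CR^{1/4}$. The exact solution therefore differs from $u^0$ by $O(R^{-3/4})$ in $L^2$ and by $O(R^{-1/4})$ in $H^1$. The same holds for $f'$.

Insert these approximations in \eqref{eq:green}. In the leading term the two radial derivatives in \eqref{eq:V} cancel, because the two functions have the same real radial profile. All remaining terms are $O(R^{-1/2}\|v\|_{L^\infty})$. So $\|\Pi(-R)\|\le CR^{-1/2}\|v\|_{L^\infty}$.

Together with \eqref{eq:poly}, this bounds $T$ at $-R,-2R,\dots,-JR$ by $C(R^{-1/2}\|v\|_{L^\infty}+R^J\delta_p)$. The Lagrange polynomials for these nodes are $O(|z|^{J-1})$, uniformly in $R\ge1$. A second use of \eqref{eq:poly} proves the lemma.
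\end{proof}

\begin{lem}\label{lem:born}
Let $\beta=J+5$. For every $R\ge1$,
\[
\cD(v)\le C\big(\|v\|_{L^\infty}^2+R^{-1/2}\|v\|_{L^\infty}+R^J\delta_p\big).
\]
\end{lem}
\begin{proof}
Let $u=R(z)\chi f$ and $u_1=R(\bar z)\chi f'$ be as in the definition of $\cD$. They solve the homogeneous equations near $M$, so their $H^3(M)$ norms are $O(|z|^2)$. Let $u_2$ solve $(P_2-z)u_2=0$ in $M$ with $u_2=u$ on $\p M$. The Dirichlet resolvent has norm $O(|z|)$ from $H^{-1}$ to $H_0^1$. Hence $\|u_2-u\|_{H^1(M)}\le C|z|^3\|v\|_{L^\infty}$. By \eqref{eq:green},
\[
(Vu,u_1)=\big(\Pi(z)u|_{\p M},u_1|_{\p M}\big)+O\big(|z|^5\|v\|_{L^\infty}^2\big).
\]
Now apply Lemma~\ref{lem:DN}.
\end{proof}

\subsection{Local stability and global uniqueness}
\begin{prop}\label{prop:loc}
Let $k$ be sufficiently large in terms of $(M,g)$, $\theta$ and $p$. If $d^*a=0$ in $M$ and $e:=\|v\|_{L^2(M)}$ is sufficiently small, then $e\le C\delta_p^\theta$.
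\end{prop}
\begin{proof}
Take $s$ from Theorem~\ref{thm:lin} for $\beta=J+5$. We need a coclosed extension $\tilde a$ of $a|_M$ with $\|\tilde a\|_s\le C\|a\|_{H^s(M)}$. Start with a bounded extension $a_0$. Then $d^*a_0$ belongs to $H_0^{s-1}(\cO)$ and has mean zero. On a connected smooth domain, the divergence has a bounded right inverse from such functions to $H_0^s$. This is Bogovski\u\i's theorem \cite[Section III.3]{Ga}, which passes to manifolds by a partition of unity. Subtracting the resulting form from $a_0$ gives $\tilde a$.

Let $\tilde w$ be a bounded extension of $w|_M$. Since $\tilde a$ is orthogonal to exact forms, Theorem~\ref{thm:lin} gives
\[
e^2=(b,\tilde a)+(w,\tilde w)\le C\cD(v)\|v\|_{H^{s+1}(M)} .
\]
Put $\gamma=(s+n)/k$, and take $k$ so large that $\gamma\le1/4$. By interpolation with the a priori bound, $\|v\|_{H^{s+1}(M)}$ and $\|v\|_{L^\infty}$ are at most $Ce^{1-\gamma}$. We may assume that $0<e<1$. Lemma~\ref{lem:born} with $R=e^{-6\gamma}$ then gives
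\[
e^{1+\gamma}\le C\big(e^{2-2\gamma}+e^{1+2\gamma}+e^{-6J\gamma}\delta_p\big).
\]
For small $e$ the first two terms are absorbed, and $e^{1+(6J+1)\gamma}\le C\delta_p$. It remains to choose $k$ so that $1+(6J+1)\gamma\le1/\theta$.
\end{proof}

The next statement is known for smooth coefficients \cite{KK}. We prove it because we need it for weak limits.

\begin{prop}\label{prop:uniq}
Let both pairs belong to $H^k(M)$. If $\Pi(z)=0$ for $\Im z=1$, then $q_1=q_2$ and $A_2=A_1+i\kappa^{-1}d\kappa$ for some $\kappa\in\mathcal G$.
\end{prop}
\begin{proof}
After a gauge transformation we may assume that $a(\nu)=0$ on $\p M$. The zero extension of $a$ then has bounded divergence. Extend $(A_2,q_2)$ by $(A_1,q_1)$ on $\cO$. The resulting operators $P_1,P_2$ on $X$ are of the kind considered in Section~\ref{sec:prelim}, with $r=0$.

Let $f\in L^2(\omega)$. Inside $M$, replace $R_1(z)f$ by the solution of $(P_2-z)u=0$ with the same boundary value. Since $\Pi(z)=0$, the result is $R_2(z)f$. Thus $(R_1(z)f,f')=(R_2(z)f,f')$ for $f,f'\in L^2(\omega)$, and the corresponding spectral measures agree. By unique continuation, $L^2(\omega)$ is cyclic for both operators. So there is a unitary operator $K$ with $KP_1=P_2K$ and $Kf=f$ for $f\in L^2(\omega)$.

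This operator maps the wave $u^f$ of $P_1$ to that of $P_2$. Hence $K$ is causal for $P_1$ and $K^*$ is causal for $P_2$. By Lemma~\ref{lem:local}, $K$ is local. Being unitary, it is multiplication by a function $\kappa$ with $|\kappa|=1$. Moreover $\kappa=K1\in H^2(X)$ and $\kappa|_\omega=1$. Comparing coefficients in $\kappa P_1=P_2\kappa$ gives $a=i\kappa^{-1}d\kappa$ and $w=0$. In particular $\kappa|_M$ is $C^1$. As $a=0$ on the connected set $\cO$, we have $\kappa=1$ on $\overline\cO\supset\p M$.
\end{proof}

\subsection{Completion of the proof}
Take $k$ from Proposition~\ref{prop:loc}, and suppose that Theorem~\ref{thm:main} fails. Then there is a sequence of pairs in $\mathcal A(k,N)$ along which $\mathbf d/\delta_p^\theta\to\infty$. Since $\mathbf d$ is bounded, $\delta_p\to0$. Along a subsequence the potentials converge weakly in $H^k$ and strongly in $C^1$.

By \eqref{eq:green}, the maps $\Pi_\ell(z)$ depend continuously on the potentials. In Lemma~\ref{lem:DN}, pass to the limit and then let $R\to\infty$. This shows that $\Pi(z)=0$ for the limits. By Proposition~\ref{prop:uniq} the limits differ by some $\kappa\in\mathcal G$, and $\kappa^{-1}d\kappa\in H^k$.

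Apply the inverse of this gauge to every $A_2$ in the sequence. Then subtract from $A_2$ the potential part of $A_2-A_1$. These operations change neither $\mathbf d$ nor $\delta_p$, and they keep the sequence bounded in $H^k$. Now $d^*a=0$ in $M$ and $e\to0$. Proposition~\ref{prop:loc} gives $\mathbf d\le2e\le C\delta_p^\theta$, a contradiction. \qed

\section{Proof of Theorem \ref{thm:counter}}\label{sec:counter}

The notation of this section is independent of Sections~\ref{sec:prelim}--\ref{sec:main}. Both examples are invariant under rotation in an angle $y\in\R/2\pi\Z$. Put $L=-i\p_y$. We call the Fourier mode $e^{ily}$ the \emph{channel} $l$, and write $u=\sum u_l(r)e^{ily}$. The Dirichlet eigenvalues of $-\Delta_g$ in channel $l$ are denoted by $E_{l,j}$; in both examples $E_{l,j}\ge l^2$.

For $A=\frac t2(\p_y)^\flat$ and $q=-|A|^2$ we have $P_{A,q}=-\Delta_g+tL$, with eigenvalues $E_{l,j}+tl$. We take $t\in[0,t_0]$, where $t_0\le1$ is so small that this pair lies in $\mathcal A(k,N/2)$. The parameter $t$ will be used to separate eigenvalues in different channels. Throughout, $\mu$ is a large integer.

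\subsection{Failure of Lipschitz stability}
On the disk, let $W_\mu=\chi(r)\cos\mu r$ with a real non-zero $\chi\in C_0^\infty(0,1)$, $|\chi|\le1$, and let $\eps=\mu^{-k-1}$. We compare $-\Delta+tL$ with $-\Delta+tL+\eps W_\mu$. Then $\mathbf d\ge c\eps$.

Both operators preserve the channels, and their eigenfunctions do not depend on $t$. Consecutive positive zeros of a Bessel function of integer order are more than $3$ apart. So the eigenvalues within a channel are uniformly separated. By perturbation theory the eigenfunction with label $(l,j)$ changes by $O(\eps)$ in $L^2$. Its eigenvalue changes by $O(\eps)$, and its trace by $O(\eps E_{l,j})$ in $H^{1/2}$. For a fixed label these changes are $o(\eps)$, because $W_\mu\to0$ weakly and $W_\mu$ vanishes near the boundary. Since $\sum E_{l,j}^{1-m}<\infty$, the labels that keep their position in the increasing order contribute $o(\eps)$ to $\delta$.

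A label $(l,j)$ with $E=E_{l,j}$ can change position only if $|E+tl-E_{l',j'}-tl'|\le2\eps$ for some $l'\ne l$. This forces $|l'|\le C\sqrt E$ and leaves $O(1)$ values of $j'$ for each $l'$. Each $(l',j')$ excludes an interval of $t$ of length at most $4\eps/|l-l'|$. So the change occurs on a set of measure $O(\eps\log E)$, and it then contributes $O(E^{1-m})$ to $\delta$.

Given $\eta>0$, choose $E_0$ with $\sum_{E_{l,j}>E_0}E_{l,j}^{1-m}\log E_{l,j}<\eta$. By Chebyshev's inequality, the moving labels above $E_0$ contribute at most $C\eta\eps$ for $t$ in a set of measure at least $t_0/2$. The labels below $E_0$ move only for $t$ in a set of measure $o(1)$. Hence $\delta\le C\eta\eps+o(\eps)$ for some $t$. This proves (a). \qed

\subsection{A trapping cylinder}
Let $M=[-3,3]\times\R/2\pi\Z$ and $g=F(r)(dr^2+dy^2)$. Here $F$ is smooth, even and non-increasing in $|r|$, with $F=1$ for $|r|\le1$ and $F=1/25$ for $|r|\ge2$. Fix a real non-zero $\chi\in C_0^\infty(-\frac14,\frac14)$ with $|\chi|\le1$, and put
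\[
\alpha=\cot\tfrac\pi8=1+\sqrt2,\qquad\eps=\mu^{-k-7},\qquad P_t^\pm=-\Delta_g+tL\pm2\eps\chi(r)\cos\big(\mu(y+\alpha r)\big).
\]
For large $\mu$ the potentials belong to $\mathcal A(k,N)$, and $\mathbf d\ge c\eps$. Rotation by $\pi/\mu$ conjugates $P_t^+$ to $P_t^-$. Since $P_t^+$ couples channel $l$ only to $l\pm\mu$, we can choose its eigenbasis so that each eigenfunction uses a single class of channels modulo $\mu$.

Fix $K\ge3$. Below, $\varphi$ is a normalized eigenfunction of $P_t^+$ that uses a single class and has eigenvalue $\lambda\le\mu^K$. All channels are taken from that class. \emph{Negligible} means $O(\mu^{-\infty})$, uniformly in $t$ and $\varphi$. We call $l$ \emph{open} if $l^2\le\lambda/16$.

Take $\chi_2\in C_0^\infty(-1,1)$ equal to one on $[-\frac34,\frac34]$, and put $v_l=\chi_2e^{-i\alpha lr}\varphi_l$. With $D=-i\p_r$, the eigenvalue equation gives
\begin{equation}\label{eq:chan}
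m_l(D)v_l=-\eps\chi(v_{l-\mu}+v_{l+\mu})+e_l,\qquad m_l(p)=(p+\alpha l)^2+l^2+tl-\lambda,
\end{equation}
where $e_l$ is supported in $\frac34\le|r|\le1$ and $\|e_l\|_{L^2}\le C\mu^K$. Let $Z_l\subset\C$ be the set of roots of $m_l$. Given $J\in\N$, join two channels $l\ne l'$ by an edge if
\[
|l-l'|\le2J\mu\quad\text{and}\quad\dist(Z_l,Z_{l'})\le5\sqrt\mu .
\]

\begin{lem}\label{lem:graph}
There is $J=J(\mu)\to\infty$, with $J\le\mu^{1/4}$, such that the following holds for large $\mu$, all $t$ and all $\lambda\ge4\mu^2$. The connected component $S$ of an open channel $l$ has at most three elements and contains no other open channel. If $\lambda>\mu^3$, then $S=\{l\}$.
\end{lem}
\begin{proof}
Suppose that $l$ is joined to $l'$ through roots $p$ and $p'$. Put $\rho=p+\alpha l$ and $\Delta=l'-l$. As $l$ is open, $|\rho|\ge0.9\sqrt\lambda$, and so $|\alpha\rho+l|\ge\sqrt\lambda$. Also
\[
0=m_{l'}(p')-m_l(p)=2\Delta(\alpha\rho+l)+O\big(\Delta^2+\sqrt{\mu\lambda}\big).
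\]
Since $\mu\le|\Delta|\le2J\mu$, we get $\lambda\le CJ^2\mu^2$. This proves the last claim.

By a diagonal argument, it suffices to prove the other claims for fixed $J$ and large $\mu$. If they fail along a sequence, divide channels and roots by $\mu$, divide $\lambda$ by $\mu^2$, and pass to a limit. We obtain $E\ge4$ and a counterexample in the following graph. The vertices $\ell$ range over a coset of $\Z$. Two of them are joined if the equations $(p+\alpha\ell)^2+\ell^2=E$ have a common root $p$. A vertex is open if $\ell^2\le E/16$.

The equation is quadratic in $\ell$, so a root $p$ is shared by at most two vertices $\ell,\ell'$. These satisfy
\[
(1+\alpha^2)(\ell+\ell')=-2\alpha p,
\]
and in particular $p$ is real. Thus all degrees are at most two. A vertex $\ell$ of degree two uses both of its roots, whose sum is $-2\alpha\ell$. Adding its two relations gives $4\ell\in(1+\alpha^2)\Z$. As $\alpha^2$ is irrational, at most one vertex has degree two. So a component has at most three vertices.

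Attach to a vertex $\ell$ and a real root $p$ the vector $(p+\alpha\ell,\ell)$, of length $\sqrt E$, and let $\vartheta$ be its angle modulo $\pi$. An open vertex has $|\vartheta|<\pi/8$. Passing to the other root replaces $\vartheta$ by $-\vartheta$. Along an edge the vector changes by a non-zero multiple of $(\alpha,1)$ and keeps its length. So it is reflected, and $\vartheta$ becomes $\pi/4-\vartheta$. One or two steps from an open vertex thus give the angles $\pi/4-\vartheta$ and $\pi/2-\vartheta$. Neither belongs to an open vertex.
\end{proof}

We next cut a component out of an eigenfunction.

\begin{lem}\label{lem:quasi}
Let $\lambda\ge4\mu^2$, and let $S$ be the component of an open channel. There is $u\in H^2\cap H^1_0(M)$ such that $(P_t^+-\lambda)u$ is negligible in $L^2$ and $u_l=1_S(l)\varphi_l$ for $|r|\ge\frac12$. Moreover, $u_l=0$ if $\dist(l,S)>J\mu$.
\end{lem}
\begin{proof}
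Let $\mathcal S$ denote the families of functions on $\R$ with $|\gamma^{(j)}|\le C_j\mu^{-j/2}$ for all $j$. We use two elementary facts. For $\gamma\in\mathcal S$, the operator $\gamma(D)$ is negligible between fixed disjoint compact sets. For $\gamma,\gamma'\in\mathcal S$ with supports $c\sqrt\mu$ apart, $\gamma(D)\chi\gamma'(D)$ is negligible.

If $\gamma\in\mathcal S$ vanishes within $\sqrt\mu/2$ of $Z_l$, then $\gamma/m_l$ and $(p+\alpha l)\gamma/m_l$ belong to $\mathcal S$. By \eqref{eq:chan}, on $|r|\le\frac12$,
\begin{equation}\label{eq:ell}
\gamma(D)v_l=-\eps(\gamma/m_l)(D)\chi(v_{l-\mu}+v_{l+\mu})+\text{negligible},
\end{equation}
and this identity may be differentiated once.

Let $Z_l^*$ be the union of the sets $Z_{l'}$ with $|l'-l|\le(J-1)\mu$. We claim that
\begin{equation}\label{eq:conc}
\chi\gamma(D)v_l\ \text{ is negligible if }\gamma\in\mathcal S\text{ vanishes within }\sqrt\mu\text{ of }Z_l^*.
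\end{equation}
Fix $i$, and choose $\gamma_0=\gamma,\gamma_1,\dots,\gamma_i\in\mathcal S$ vanishing within $\sqrt\mu/2$ of $Z_l^*$, with $\gamma_{j+1}=1$ within $c\sqrt\mu$ of $\supp\gamma_j$. For $|l'-l|\le j\mu$, formula \eqref{eq:ell} gives
\[
\|\chi\gamma_j(D)v_{l'}\|\le C\eps\max_\pm\|\chi\gamma_{j+1}(D)v_{l'\pm\mu}\|+\text{negligible}.
\]
As $J\to\infty$, we may iterate this $i$ times, which gives the bound $O(\eps^i)$. Since $i$ is arbitrary, \eqref{eq:conc} follows.

Take a smooth $\eta$ equal to one on $[0,4]$ and zero on $[9,\infty)$, and set
\[
b_l(p)=1-\prod_{l'\in S,\ |l'-l|\le J\mu}\ \prod_{p'\in Z_{l'}}\big(1-\eta(|p-p'|^2/\mu)\big).
\]
There are at most six factors, so $b_l\in\mathcal S$. Because $S$ is a component,
\begin{equation}\label{eq:const}
b_l=1_S(l')\ \text{ within }2\sqrt\mu\text{ of }Z_{l'},\qquad\text{whenever }|l'-l|\le J\mu .
\end{equation}
Take $\chi_1\in C_0^\infty(-\frac12,\frac12)$ equal to one on $[-\frac13,\frac13]$. Put $c_l=b_l-1_S(l)$ and
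\[
u_l=1_S(l)\varphi_l+\chi_1e^{i\alpha lr}c_l(D)v_l .
\]
The support properties are clear. By \eqref{eq:const}, formula \eqref{eq:ell} applies to $c_l$. It shows that $c_l(D)v_l$ and its derivative are negligible on $\supp\chi_1'$. Using \eqref{eq:chan}, we find that the $l$th component of $(P_t^+-\lambda)u$ is, up to a negligible term,
\[
\eps\chi_1e^{i\alpha lr}\sum_{l'=l\pm\mu}\big(\chi\,b_{l'}(D)-b_l(D)\chi\big)v_{l'} .
\]

Choose $\gamma\in\mathcal S$ that vanishes within $\sqrt\mu$ of $Z_{l'}^*$ and equals one beyond distance $\frac32\sqrt\mu$. The contribution of $\gamma(D)v_{l'}$ is negligible, by \eqref{eq:conc} applied to $\gamma$ and to $b_{l'}\gamma$. The operator acting on the rest of $v_{l'}$ has the Fourier kernel
\[
\hat\chi(p-p')\big(b_{l'}(p')-b_l(p)\big)\big(1-\gamma(p')\big).
\]
By \eqref{eq:const} this vanishes for $|p-p'|\le\sqrt\mu/2$, so the operator is negligible. Only $O(J)$ channels occur, and the lemma follows.
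\end{proof}

\begin{lem}\label{lem:gap}
There is $\gamma_0>0$ such that, for every $l$, an interval of length $\gamma_0$ contains at most two of the numbers $E_{l,j}$.
\end{lem}
\begin{proof}
Suppose that there are three, one of which is $E>0$. A non-zero real combination $w$ of the eigenfunctions then satisfies $w(0)=w'(0)=w(\pm3)=0$ and
\[
w''+(EF-l^2)w=f,\qquad\|f\|\le C\gamma_0\|w\|.
\]
The energy $e=w'^2+(EF-l^2)w^2$ satisfies $e(0)=0$ and $e'=EF'w^2+2fw'$. Since $rF'\le0$, we get $e\le2\|f\|\|w'\|$ everywhere. On the other hand, $\int e=2\|w'\|^2+\int fw$. With the Poincar\'e inequality this gives $\|w'\|^2\le C\gamma_0\|w'\|^2$, which is false for small $\gamma_0$.
\end{proof}

\begin{prop}\label{prop:t}
For large $\mu$ there is $t\in[0,t_0]$ such that every $\varphi$ has at most one open channel with $|\varphi_l'(3)|+|\varphi_l'(-3)|\ge\mu^{-3K}$.
\end{prop}
\begin{proof}
Call $t$ bad if some $\varphi$ has two such channels $l\ne l'$. One of them has modulus at least $\mu/2$, so $\lambda\ge4\mu^2$. By Lemma~\ref{lem:graph}, their components $S,S'$ are disjoint. Let $u,u'$ be given by Lemma~\ref{lem:quasi}. The equation for $\varphi_l$ on $2\le|r|\le3$ bounds the traces by $C\lambda\|u\|$, so $\|u\|\ge\mu^{-5K}$, and likewise for $u'$. After normalization, $u$ and $u'$ are thus still quasimodes with a negligible error $\sigma$. In particular
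\begin{equation}\label{eq:unpert}
\|(-\Delta_g+tL-\lambda)u\|\le3\eps .
\end{equation}
For $w$ supported in $[-\frac12,\frac12]$ we have $\|w\|\le C\|w''+cw\|$, uniformly in $c\in\R$. Indeed, use variation of constants for $c>0$ and the Poincar\'e inequality for $c\le0$. Therefore the part of $u$ in the channels outside $S$ has norm $O(\eps)$. The same holds for $u'$ and $S'$.

\emph{Case 1: $\lambda\le\mu^3$.} By \eqref{eq:unpert}, $\lambda$ is within $C\eps$ of some $E_{l_1,j_1}+tl_1$ with $l_1\in S$, and of some $E_{l_2,j_2}+tl_2$ with $l_2\in S'$. As $l_1\ne l_2$, the two labels confine $t$ to an interval of length $C\eps$. By Weyl's law there are $O(\mu^6)$ pairs of labels. These bad values of $t$ have measure $O(\mu^6\eps)=o(1)$.

\emph{Case 2: $\lambda>\mu^3$.} Now $S=\{l\}$, so $\|(L-l)u\|\le CJ\mu\eps=o(1)$. Divide the real line into intervals of length $\gamma_0/3$. By \eqref{eq:unpert} and Lemma~\ref{lem:gap}, $u$ is within $O(\eps)$ of a space of dimension at most two. This space depends only on $l$ and on the interval containing $\lambda-tl$. Cover its unit sphere by a bounded number of balls of radius $1/10$. Label $u$ by $l$, the interval, and a ball within $O(\eps)$ of $u$. Label $u'$ in the same way. There are $O(\mu^{4K})$ pairs of labels.

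Suppose that $(t,\lambda,u,u')$ and $(\tilde t,\tilde\lambda,\tilde u,\tilde u')$ have the same labels. Then $|(u,\tilde u)|\ge\frac12$. Since $P_t^+-P_{\tilde t}^+=(t-\tilde t)L$, we have
\[
(\lambda-\tilde\lambda)(u,\tilde u)=(t-\tilde t)(Lu,\tilde u)+O(\sigma).
\]
Hence $\lambda-\tilde\lambda=(t-\tilde t)(l+o(1))+O(\sigma)$. The same identity holds with $l'$ in place of $l$, and so $|t-\tilde t|=O(\sigma)$. These bad values of $t$ have measure $O(\mu^{4K}\sigma)=o(1)$. So some $t$ is not bad.
\end{proof}

\subsection{Failure of H\"older stability}
Take $t$ from Proposition~\ref{prop:t}. Suppose that $l$ is not open and $|l|\ge\mu/2$. On each of the intervals $2\le|r|\le3$, the function $\varphi_l$ is a multiple of $\sinh(\varkappa(3-|r|))$, where
\[
\varkappa^2=l^2-\tfrac1{25}(\lambda-tl)\ge\tfrac14l^2 .
\]
Hence $|\varphi_l'(\pm3)|\le Ce^{-|l|/4}$. The condition $|l|\ge\mu/2$ holds for every channel of the class, except possibly the one of least modulus. That one is open as soon as any channel is. So there is a channel $l_\varphi$ such that all other channels together contribute $O(\mu^{-2K})$ to the $H^{1/2}$ norm of the Neumann trace of $\varphi$.

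As the corresponding eigenfunction of $P_t^-$ we take $e^{-i\pi l_\varphi/\mu}\varphi(r,y+\pi/\mu)$. It has the same eigenvalue and the same component in channel $l_\varphi$. The two traces therefore differ by $O(\mu^{-2K})$ in $H^{1/2}$. Eigenfunctions with $\lambda>\mu^K$ are simply rotated.

For $n>2$ we multiply $M$ by a flat torus of dimension $n-2$ and use product eigenfunctions. In every dimension the eigenvalues coincide, and the traces with eigenvalue at most $\mu^K$ differ by $O(\mu^{-K})$ in $H^{1/2}$. The bounds \eqref{eq:weyl} control the remaining traces, and we obtain
\[
\delta\le C\mu^{-K}+C\sum_{\lambda_j>\mu^K}j^{-2m/n}\lambda_j\le C\mu^{-K}+C\mu^{-K(m-1-n/2)},\qquad\mathbf d\ge c\mu^{-k-7}.
\]
Given $\theta>0$, choose $K$ so large that $\theta K\min(1,m-1-n/2)>k+7$. Then $\delta^\theta/\mathbf d\to0$ as $\mu\to\infty$. This proves (b). \qed

\end{document}
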